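# The multinucleation time of the 2d Potts model for every $q>4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the decay of the supercooled disordered phase of the square-lattice Potts model, for every integer $q>4$, under Metropolis dynamics at inverse temperature $\beta_c+\delta$. The system starts in equilibrium conditioned on the absence of supercritical droplets. We prove that, as $\delta\to0$, the excess energy stays on a plateau equal to the latent heat $\ell$, and we find the exact exponential duration of the plateau. On a torus of side $e^{a/\delta}$ it is $e^{\lambda/\delta}$ to leading order, with $\lambda=\max(\lambda_0-2a,\lambda_0/3)$ and $\lambda_0=|W|/\ell$. Here $W$ is the Wulff shape of the order–disorder interface. For $a>\lambda_0/3$, all $q$ phases nucleate before the plateau ends.

## 1. Introduction

A system cooled through a first-order transition can remain for a long time in the phase that has lost its stability. Supercooled water is the everyday example. The new phase appears only after a fluctuation has produced a droplet large enough to grow.

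The Ising model in a weak opposing field $H$ shows the mechanism most simply. In two dimensions a droplet costs a free energy proportional to its perimeter and gains one proportional to its area. The balance gives a barrier $A/H$, so critical droplets appear at rate $e^{-A/H}$ per site. In a small sample the first droplet takes over. In a large one, a site is reached by time $t$ if a droplet is born in a space-time cone of volume about $t^3$, and the lifetime is $e^{A/3H}$ [5]. Schonmann and Shlosman [4] proved the latter law, using the monotonicity of the Ising dynamics.

Multinucleation, in which several equivalent phases compete, is harder. The dynamics is not monotone, and droplets of different colours cannot merge. They might therefore jam into a foam that stops the growth and changes the exponent.

The aim of this work is to rule this out and to obtain the exact exponent in the Potts model.

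## 2. Results

The Potts Hamiltonian on the $L\times L$ torus is
$$H_P=-\sum_{\langle xy\rangle}\mathbf 1\{\sigma_x=\sigma_y\},\qquad \sigma_x\in\{1,\dots,q\}.$$
We fix $q>4$ and take $\beta=\beta_c+\delta$, where $\beta_c=\ln(1+\sqrt q)$. Each site, at rate one, proposes a uniform colour and accepts it with probability $\min(1,e^{-\beta\Delta H_P})$. Our observable is the excess energy
$$\phi_E(t)=e(t)-e(\infty),$$
where $e(t)$ is the mean energy per site and $e(\infty)$ is its infinite-volume equilibrium value.

Corberi, Cugliandolo, Esposito and Picco [1] found numerically that $\phi_E$ has a plateau, which ends abruptly at a nucleation time $\tau_N$. Later work described the metastable state at large $q$ [3], observed its resemblance to the critical state and counted the nucleating phases [2]. Reference [2] lists as open both the lifetime at finite $q$ and the survival of the metastable state in the thermodynamic limit. Droplet theory has been applied to the model non-rigorously [6, 7]. Rigorous dynamical results near the transition concern mixing at $T_c$ [8] or above it [9]. We address the lifetime below $T_c$.

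We use the Edwards–Sokal measure $\pi$ on spins $\sigma$ and edges $\omega$ [10]. Given the spins, each edge between equal spins is open with probability $p=1-e^{-\beta}$. *Clusters* are the components of $\omega$; they are monochromatic. After each update at a site we redraw its four edges. This leaves the spin dynamics unchanged and is reversible for $\pi$.

Let $\mathbb P^0$ and $\mathbb P^1$ be the free and wired random-cluster (FK) measures at $\beta_c$, with a subscript for finite domains. We use three known facts.

- Cluster diameters have exponential tails under $\mathbb P^0$, and $P_\infty=\mathbb P^1(0\leftrightarrow\infty)>0$ [11].
- Every Potts Gibbs state at $\beta_c$ is a mixture of the disordered state and the $q$ ordered states [12, Theorem 1.2].
- Their energies per site, $e_d$ and $e_o$, differ by the latent heat [13]
$$\ell=e_d-e_o=2\big(1+q^{-1/2}\big)\tanh\frac\vartheta2\prod_{k\ge1}\tanh^2k\vartheta,\qquad 2\cosh\vartheta=\sqrt q .$$

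Also, $e(\infty)\to e_o$ as $\delta\to0$. Define a norm $\tau$ and its Wulff shape by
$$\tau(x)=-\lim_{k\to\infty}\frac1{2k}\ln\mathbb P^0(0\leftrightarrow\lfloor kx\rfloor),\qquad W=\{y:\ y\cdot x\le\tau(x)\text{ for all }x\}.$$
Thus $\tau$ is half the inverse correlation length. Its role as the order–disorder surface tension goes back to [14]; see [15] for the related wetting phenomenon.

A cluster is *supercritical* if the boundary of its convex hull has $\tau$-length greater than $2|W|/(\ell\delta)$, or if it winds around the torus. Let $\mathcal M$ be the event that there is no such cluster. The supercooled state is the restricted ensemble $\mu=\pi(\,\cdot\mid\mathcal M)$, in the sense of Penrose and Lebowitz [16].

**Theorem.** *Let $\delta\to0$ with $\delta\ln L\to a\in(0,\infty]$, start the dynamics from $\mu$, and put*
$$\lambda_0=\frac{|W|}{\ell},\qquad\lambda(a)=\max\Big(\lambda_0-2a,\ \frac{\lambda_0}3\Big).$$

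*(i) If $\lambda<\lambda(a)$, then $\sup_{t\le e^{\lambda/\delta}}|\phi_E(t)-\ell|\to0$.*

*(ii) If $\lambda>\lambda(a)$, there is $\eta>0$ such that, for all small $\delta$, $\phi_E(t)\le\ell-\eta$ at some $t\le e^{\lambda/\delta}$.*

*(iii) If $a>\lambda_0/3$, there is $\lambda<\lambda_0/3$ such that supercritical clusters of all $q$ colours appear before time $e^{\lambda/\delta}$, with probability tending to one.*

*(iv) For $\lambda>\lambda_0$, conclusion (ii) holds from every translation-invariant initial state, including the infinite-temperature one.*

If $\tau_N(\eta)$ is the first time at which $\phi_E\le\ell-\eta$, then (i) and (ii) say that $\delta\ln\tau_N(\eta)\to\lambda(a)$ when first $\delta\to0$ and then $\eta\to0$.

We first compute the weights of droplets. We then show that every order–disorder front dissipates free energy, whatever colours lie behind it. Finally we convert dissipation into growth.

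### Conventions

Put $n=1/(\ell\delta)$ and $\Gamma=|W|$, so that $e^{\Gamma n}=e^{\lambda_0/\delta}$. Let $B(x,r)$ be the square of radius $r$ about $x$; diameters are measured in the sup norm. Constants $C$ depend only on $q$. Constants $c>0$ and the symbols $O,o$ may depend on all parameters fixed before $n\to\infty$.

We freely use FKG, duality, finite energy and the domain Markov property [10]. In particular, exploring whole clusters of a free measure leaves a free measure on the remaining graph.

For a convex set $D$, let $S(D)$ be the $\tau$-length of its boundary and let $F(D)=S(D)-|D|$. Since $\tau$ is invariant under quarter turns, $S(D)$ is twice the mixed area of $D$ and $W$. Let the *inradius* $r$ be the largest number such that $D$ contains a translate of $rW$. The Wulff and Bonnesen inequalities [17] state that
$$|D|\le S(D)^2/4\Gamma,\qquad |D|\le rS(D)-r^2\Gamma .\tag{1}$$
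The second is an equality for a *stadium* $rW+I$, where $I$ is a segment. We have $F(rW)=\Gamma-\Gamma(1-r)^2$ and, for $r\le1$,
$$F(D)\ge(1-r)S(D)+r^2\Gamma\ge F(rW),\qquad F(rW+I)=F(rW)+(1-r)S(I).\tag{2}$$

The *size* of a cluster $\mathcal C$ is $S(\mathcal C)=S(n^{-1}\operatorname{conv}\mathcal C)$, so supercritical means size above $2\Gamma$. A cluster is *mesoscopic* if its diameter is at least $m=\lfloor n^{1/4}\rfloor$. Let $\mathcal O(D)$ be the event that an open circuit surrounds $nD$.

### The weight of a droplet

**Lemma 1.** *(a) For convex bodies $D\subset\operatorname{int}D'$, $\ \mathbb P^0_{nD'}(\mathcal O(D))\ge e^{-nS(D)-o(n)}$.*

*(b) Under $\mathbb P^0$, the cluster of the origin has size at least $1$ with probability at most $e^{-n+o(n)}$.*

*Proof.* (a) Take strictly nested convex polygons $D\subset D_1\subset D_2\subset D_3\subset D_4\subset D'$, and work under $\mathbb P^0_{nD_4}$. With probability at least $1/2$, a dual circuit in $nD_2$ surrounds $nD_1$. Given the edges of $nD_2$, an open circuit follows $n\partial D_3$ with probability at least $e^{-2nS(D_3)-o(n)}$. To see this, apply FKG to a chain of connections of large fixed length, each inside a fixed box with free boundary.

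Now condition instead on the outermost open circuit. Its interior is wired, so the probability of having both circuits is at most
$$\mathbb P^0_{nD_4}(\mathcal O(D_1))\ \mathbb P^1_{nD_4}(\text{a dual circuit surrounds }nD_1)\le\mathbb P^0_{nD'}(\mathcal O(D))^2,$$
by self-duality. Take square roots and let $D_3$ approach $D$.

(b) It suffices to treat sizes in $[1,1+1/n)$ and sum over the larger scales. By compactness we may assume that the rescaled hull is close to a fixed convex $D$ with $S(D)=1$. Choose extreme points $x_1,\dots,x_k$ of $D$, in cyclic order, spanning a polygon with $S\ge1-\eta$. For small $\kappa$, let $D^\kappa$ be the $\kappa$-neighbourhood of $D$. Let $w$ be the probability that a cluster contained in $nD^\kappa$ passes within $\kappa n$ of every $nx_i$.

Given such a cluster, with probability at least $1/2$ no open path joins $nD^\kappa$ to the complement of $nD^{2\kappa}$. So under $\mathbb P^0_{nD^{2\kappa}}$ the $k$ neighbourhoods are connected with probability at least $w/2$.

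Under $\mathbb P^1_{nD^{3\kappa}}$, the dual of (a) gives a dual circuit around $nD^{2\kappa}$ with probability at least $e^{-nS(D^{2\kappa})-o(n)}$. Inside the outermost one, the connection above occurs with probability at least $w/2$. Join it to the boundary by $k$ open paths near the points $nx_i$, at a cost $e^{-Ck\kappa n}$.

The dual circuit is now cut into $k$ arcs, running from near $nx_i$ to near $nx_{i+1}$. By planarity they lie in distinct dual clusters. Explore these one at a time and use $\mathbb P^0(0\leftrightarrow x)\le e^{-2\tau(x)}$. The probability of such arcs is at most $e^{-2n(1-\eta)+Ck\kappa n}$. Hence $w\le e^{-n(1-2\eta-Ck\kappa)+o(n)}$. Let $\kappa\to0$ and then $\eta\to0$. ∎

Let $H$ be any subgraph with $O(n^2)$ vertices. Exploring its clusters one at a time and using (b) at every scale, we get for each $\eta>0$ and large $n$
$$\mathbb E^0_H\exp\Big((1-\eta)\,n\sum_{\mathcal C\text{ mesoscopic}}S(\mathcal C)\Big)\le(1+e^{-cm})^{O(n^2)}\le2.\tag{3}$$

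Next we treat the bulk term. Let $\chi_x$ be the indicator that $x$ is connected to $\partial B(x,m)$. The *mass* of a set of vertices is $M(V)=(P_\infty n^2)^{-1}\sum_{x\in V}\chi_x$. Let $\omega_x\in\{0,1,2\}$ count the open edges going right or up from $x$. With $p_c=1-e^{-\beta_c}$, put
$$Z_x=\omega_x/p_c+e_d-\ell\chi_x/P_\infty .$$
The FK measure at $\beta$ is the critical one reweighted by $e^{h|\omega|}$, where $h=\ln\big((e^\beta-1)/\sqrt q\big)=\delta/p_c+O(\delta^2)$.

**Lemma 2.** *At $\beta_c$ or $\beta$, uniformly in the spins and edges outside $B(x,2m)$, the conditional mean of $Z_x$ is $o(1)$ and that of $\chi_x$ is at most $P_\infty+o(1)$.*

*For the critical FK measure in $Q=nD$, with $D$ a convex body and any boundary condition, the following hold outside an event of probability $e^{-n^{5/4}}$:*
$$h|\omega|=-\delta e_d|Q|+nM(Q)+o(n),\qquad M(\mathcal C)\le n^{-2}|\operatorname{conv}\mathcal C|+o(1)S(\mathcal C)\ \text{ for all }\mathcal C.\tag{4}$$

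*Proof.* Since $\delta m^2\to0$, we may work at $\beta_c$. The probability that $x$ is connected to distance $k$ but not to distance $m$ is at most $Ce^{-ck}$, as one sees by exploring the clusters of $\partial B(x,m)$. So $\chi_x$ is uniformly approximated by a local function. Every limit of the conditional laws is a Gibbs state, hence a mixture of pure states, and in each pure state the first claim holds by definition.

For (4), take free boundary conditions first. Apply Azuma's inequality on each sublattice of spacing $5m$, to $\sum Z_x$ over $Q$ and to $\sum\chi_x$ over each square of side $n^{9/10}$. Deviations of a fixed positive density have probability at most $e^{-cn^{13/10}}$. The first sum gives the first relation.

If $S(\mathcal C)\ge n^{-1/20}$, covering the hull by the squares gives the second relation. Otherwise $M(\mathcal C)\le CS(\mathcal C)^2$ suffices. Changing the boundary condition costs only $e^{O(n)}$. ∎

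The total mass is bounded. So (3) gives, for bounded $f$ and any event $\mathcal A$ on which $\sum_{\text{mesoscopic}}(S(\mathcal C)-M(\mathcal C))\ge f$,
$$\mathbb E_H^0\big[e^{nM(H)};\mathcal A\big]\le e^{-nf+o(n)}.\tag{5}$$

Fix $K>2\Gamma$. A cluster is *heavy* if its size exceeds $K$, or if it is supercritical and has mass above $\Gamma$. Write $S_Q$ for the total size of the mesoscopic clusters meeting $Q$.

**Lemma 3.** *Take a family of clusters that is closed under connected subgraphs, contains all clusters of size at most $2\Gamma$, and contains no heavy one. Condition $\pi$ on all clusters belonging to this family. Let $Q$ be a square of side $O(n)$. Uniformly in the edges farther than $CKn$ from $Q$:*

*(a) for $0<t\le2\Gamma$, the event $S_Q\ge t$ has probability at most $e^{-n(t-t^2/4\Gamma)+o(n)}$;*

*(b) $M(Q)\le S_Q^2/4\Gamma+o(1)$ outside an event of probability $e^{-n^{6/5}}$.*

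*Proof.* Work in the square enlarged by $CKn$. Explore the clusters touching its boundary, and let $H$ be the rest. The explored clusters do not reach $Q$. The constraint splits into one on them and one on $H$.

By (4), we may replace the weight $e^{h|\omega|}$ by $e^{nM(\text{explored})}e^{nM(H)}$, up to a constant and a factor $e^{o(n)}$. For each explored part, $H$ contributes at least $1/2$ to the normalisation, since it typically has no mesoscopic cluster. Closing the boundary edges shows that the normalisation is at least $e^{-O(n)}$. The failure of (4) thus remains negligible, and (b) follows from (1).

Put $f(t)=t-t^2/4\Gamma$ for $t\le2\Gamma$ and $f(t)=t/2$ beyond. This function is increasing and subadditive. By (1), (4) and the definition of heavy, every allowed cluster has $S-M\ge(1-o(1))f(S)$. Now (5) gives (a). ∎

**Lemma 4.** *Let $D\subset\operatorname{int}D'$ be convex bodies, where $D'$ has inradius below $1$ or lies in a translate of $\frac32W$. Let $\mathbb P_{D,D'}$ be the free FK measure at $\beta$ in $nD'$, conditioned on all edges of $nD$ being open. Let $F_*$ be the minimum of $F(E)$ over convex $E$ with $D\subset E\subset D'$. Under $\mathbb P_{D,D'}$:*

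*(a) for convex $E$ with $D\subset E\subset\operatorname{int}D'$, the event $\mathcal O(E)$ has probability at least $e^{-n(F(E)-F_*)-o(n)}$;*

*(b) if all minimisers lie in the interior of a convex body $D^+$, then for fixed $s>0$ an open path of diameter $sn$ outside $nD^+$ has probability at most $e^{-cn}$;*

*(c) for a closed strip $\Sigma\supset D$, the cluster of $nD$ stays in $n\Sigma$ with probability at most $e^{-n(F_\Sigma-F_*)+o(n)}$, where $F_\Sigma$ is the minimum restricted to $E\subset\Sigma$.*

*Proof.* The free measure at $\beta$ is proportional to
$$w(\mathcal A)=\mathbb E^0_{nD'}\big[e^{h|\omega|+\delta e_d|nD'|};\mathcal A\big].$$
By (1) and (2), $F\ge cS$ on convex subsets of $D'$. Hence (4) and (5) give $w(\mathcal A)\le e^{-nf+o(n)}$ whenever the values of $F$ on the rescaled mesoscopic hulls sum to at least $f$ on $\mathcal A$.

Conversely, $w(\mathcal O(E))\ge e^{-nF(E)-o(n)}$, even if the circuit is confined to a neighbourhood of $nE$. This follows from Lemma 1(a) and Jensen's inequality. Indeed, conditionally on this increasing event, the edges of $nE$ dominate $\mathbb P^1$ and the others dominate the free measure.

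Let $\mathcal I$ be the event that an open circuit inside $nD$ surrounds a slightly smaller body. Conditioning on $\mathcal I$ gives a measure dominated by $\mathbb P_{D,D'}$. Also $w(\mathcal I\cap\mathcal O(E))\ge\frac12w(\mathcal O(E))$, since the interior of the outermost circuit is wired. Applying the two bounds to $w(\,\cdot\,\cap\mathcal I)/w(\mathcal I)$, and letting the smaller body approach $D$, gives (a) and (c).

For (b), condition instead on an open circuit in $nD^+$ surrounding $nD$. This event has weight at least $e^{-nF_*-o(n)}$. Outside the innermost such circuit, the law dominates $\mathbb P_{D,D'}$. If the path belongs to the cluster of the circuit, that cluster has $F\ge F_*+c$ by compactness. Otherwise the path belongs to a second cluster, which has $F\ge c$. ∎

### Fronts dissipate free energy

We fix parameters in the following order: a small $\varepsilon$ with $1/\varepsilon$ an integer; then $\theta\ll\varepsilon^2$; then $s\ll\theta\varepsilon$ and $\rho\gg1/\theta$; finally a large $N$.

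For a function $u\ge0$ write $\nu=u^2\pi$. Let $\mathcal D_V=\sum_{x\in V}\mathcal D_x(u)$ be the part of the Dirichlet form due to updates in $V$.

Call $V$ *thin* if it lies in the layer of width $C\varepsilon n$ around a stadium of diameter $O(n)$, or around a point. Ordering its vertices along the layer gives cuts of at most $C\varepsilon n$ edges. The canonical-path bound [18] then gives
$$\pi\big[\operatorname{Var}(u\mid\text{configuration outside }V)\big]\le e^{C\varepsilon n}\mathcal D_V .\tag{6}$$
To include the edges, apply the spin inequality to the average of $u$ over the edges touching $V$, and the Efron–Stein inequality to those edges, which are independent given the spins.

A *move* reveals part of the configuration by an exploration, including everything outside a fixed thin set $V$, and redraws the rest from its conditional law. Further conditioning lowers the mean variance, so (6) applies. Writing $u$ as its conditional mean plus a fluctuation gives two rules.

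If a move takes each configuration of $\mathcal A$ into $\mathcal A'$ with probability at least $w$, then
$$\nu(\mathcal A)\le\frac3w\big(\nu(\mathcal A')+e^{C\varepsilon n}\mathcal D_V\big).\tag{7}$$
If it keeps each configuration of $\mathcal A$ in $\mathcal A$ with probability at most $w$, and $\mathcal A''$ is the set of all possible outcomes, then
$$\nu(\mathcal A)\le2w\,\nu(\mathcal A'')+2e^{C\varepsilon n}\mathcal D_V .\tag{8}$$

A cluster is *large* if its diameter is at least $sn$. There is a *front* at $z$ if $z$ belongs to a large cluster and lies within distance $1$ of a disc of radius $\rho n$ that meets no large cluster.

**Lemma 5.** *For every event $\mathcal X$,*
$$\nu(\mathcal X,\text{ front at }z)\le e^{-cn}\nu(\mathcal X')+e^{C\varepsilon n}\mathcal D_{B(z,Cn)} .$$
*Here $\mathcal X'$ consists of the configurations obtained from $\mathcal X$ by a change in $B(z,Cn)$ that either is confined to a thin set or leaves a cluster of size at least $\Gamma$ meeting that square.*

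*Proof.* The idea is that a narrow protrusion gains free energy by retracting. If there is none, one cluster is exposed over the full width of a critical droplet. A droplet can then slide out of it at almost no cost and expand.

Use $n$ as the unit of length and $z$ as the origin. Choose linear coordinates $(x,y)$ such that no large cluster meets $[-30,30]\times[\theta,30]$ and
$$W\subset[-1,1]^2,\qquad\pm(1,0)\in W,\qquad\pm(b,1)\in W\text{ for some }b.$$
For this, take $y=0$ nearly tangent to the disc, and let $x=1$ support $W$ at its boundary point $(1,0)$. Since $\rho\gg1/\theta$, finitely many frames suffice. We take a union bound over the polynomially many choices of frames, positions and colours below. Lattice rounding is absorbed by the margins.

*Step 1: narrow protrusions retract.* Consider the following property, for all vertices $o\in[-10,10]^2$ and all $d\in\{(0,1),(\pm1,0)\}$.

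> **(R)** Let $Y=o+(1-2\theta)W$. Suppose a vertex $v$ of a large cluster reaches, by open paths avoiding $Y$, only points of $Y+[0,5]d$. Then $v\in o+(1-\theta)W$.

Suppose (R) fails. Take equally spaced radii $1-\frac32\theta=r_0<\dots<r_{5/\varepsilon}=1-\theta$, and put $D_j=o+r_jW+[0,5-j\varepsilon]d$. For some $j$, the set reached from $v$ lies in $D_j$ but not in $D_{j+1}$.

Let $D$ and $D^+$ be the stadiums with the same segment as $D_{j+1}$, and with radii slightly below $r_j$ and equal to $(r_j+r_{j+1})/2$, respectively. Reveal $D$, and every open component of its complement that is not contained in $D_j$. The unrevealed set is thin. It contains an open path of diameter $sn/2$ lattice units outside $D^+$.

Whatever the boundary colours, the unrevealed edges are dominated by $\mathbb P_{D,D_j}$, because distinct colours only forbid connections. If $D$ had radius exactly $r_j$, then (1) would give
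$$F(E)-F(D)\ge(1/r_j-1)(|E|-|D|)\qquad\text{for }D\subset E\subset D_j,$$
and $D$ would be the unique minimiser. So for a radius close enough to $r_j$, all minimisers lie in $\operatorname{int}D^+$. Lemma 4(b) and (8) settle this case.

*Step 2: one cluster is exposed.* Assume (R). The component of the origin in $\{y\ge-1+5\theta\}$ has horizontal extent at least $2-20\theta$. Otherwise, centre $Y$ at height $-1$ so that it covers the projection of this component on the line $y=-1+5\theta$. This is possible because that slice of $Y$ has length at least $2-14\theta$. Then (R) fails for the origin, with $d=(0,1)$.

Hence some vertical strip $\Sigma$ of width $2-20\theta$, within $|x|\le2$, has an open crossing in the band $-1+5\theta\le y\le\theta$. Let $\gamma$ be the highest one. Let $\Sigma'$ be $\Sigma$ with $3\theta$ removed from each side. We claim that no other large cluster meets $\Sigma'$ above $\gamma$ and below height $30$.

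Suppose $v$ is a vertex of one. Its component within $\Sigma$ cannot touch both sides, since $\gamma$ is highest. Say it misses the left side; the other case is the same with signs reversed. Let $(x_1,y_1)$ be the right end of $\gamma$, and centre $Y$ at $o=(x_1+1-3\theta,\,y_1)$.

For every height $y$ in the band, the point $o+(y-y_1)(b,1)$ lies in $Y$ and has abscissa at least $x_1+\theta$. So $Y$ contains a segment from $(x_1,y_1)$ to the line $y=\theta$, lying to the right of $\Sigma$.

An open path from $v$ that avoids $Y$ cannot cross this segment, the path $\gamma$, or the line $y=\theta$. Nor can it reach the left side of $\Sigma$, by our assumption on $v$ and the choice of $\gamma$. It therefore stays in $Y+[0,5](-1,0)$. By (R), the abscissa of $v$ is at least $x_1-2\theta$. This contradicts $v\in\Sigma'$ and proves the claim.

*Step 3: a droplet slides out.* Shift $x$ so that $\Sigma=\{|x|\le1-10\theta\}$, and suppose $\gamma$ has colour $1$. For $0\le j\le k=7/\varepsilon$ put
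$$r=1-16\theta,\quad o_j=(0,-3+j\varepsilon),\quad Y_j=rW+[o_0,o_j],\quad U_j=(r+2\theta)W+[o_0,o_j].$$
Move $j$, for $j<k$, reveals:

- everything outside $U_{j+1}$, and all clusters of colour other than $1$ that are not contained in $U_{j+1}$;
- then, in the rectangle $\Sigma\cap\{|y|\le20\}$, the lowest open crossing of colour $1$ that passes above $Y_j$ and above the parts in $\Sigma'$ of the large other-coloured clusters just revealed, together with everything beneath it.

The move *succeeds* if afterwards such a crossing passes above $Y_{j+1}$. The crossing required for move $0$ exists by Step 2. For later moves it exists by the previous success.

Every unrevealed edge leading to a revealed vertex leads to colour $1$. So the unrevealed edges have an FK law with those vertices wired. Put $D=o_j+rW$ and $D'=(r+\theta)W+[o_j,o_{j+1}]$. A revealed other-coloured cluster that meets $D'$ is large, so it meets $D'$ only beneath the crossing. Therefore, if we declare all edges beneath the crossing open, the edges of $D'$ dominate $\mathbb P_{D,D'}$.

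In this completed configuration, a circuit around $rW+[o_j,o_{j+1}]$ implies success, since its arcs above the crossing are attached to it. By Lemma 4(a) and (2), success has probability at least $e^{-C\theta\varepsilon n}$. Thus the $k$ applications of (7) cost a factor $e^{C\theta n}$ in total.

After $k$ successes nothing has changed outside $U_k$. The other-coloured clusters not contained in $U_k$ are the original ones. In particular, no large cluster meets the zones $1-13\theta\le|x|\le1-10\theta$, $1\le y\le20$. So these zones lie above the crossing, whose ends have height at most $1$.

Make one last move of the same kind, with inner set $Y_k$ and outer set $U_k\cup(o_k+(1+2\varepsilon)W)$. Put $D=o_k+rW$ and $D'=o_k+(1+\varepsilon)W$. A revealed other-coloured cluster meeting $D'$ would be an original large cluster above height $\theta$, so there is none. The completed configuration again dominates $\mathbb P_{D,D'}$.

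Before this move, the cluster of $D$ in $D'$ stays in $\Sigma$, because it cannot cross the zones. By Lemma 4(c) and (2), this decreasing event has conditional probability at most
$$e^{-n[F(rW)-F((1+\varepsilon)W)]+o(n)}=e^{-n\Gamma(\varepsilon^2-256\theta^2)+o(n)} .$$
Since $\theta\ll\varepsilon^2$, this beats the factor $e^{C\theta n}$. Every outcome retains the crossing, whose hull contains $D$ and so has size at least $\Gamma$. Applying (8) completes the proof. ∎

We now draw four consequences. A vertex is *void* if the disc of radius $\rho n$ about it meets no large cluster. Let $n^2N_0(x)$ and $n^2N_1(x)$ count the void and non-void vertices in $B(x,Nn)$, and put $Q_x=B(x,2Nn)$. Call $x$:

- *sparse* if $N_1(x)<N$;
- *mixed* if $\min(N_0(x),N_1(x))\ge N$;
- *empty* if no large cluster meets $Q_x$;
- *marked* if $S_{Q_x}\ge\Gamma$ or $M(Q_x)\ge\Gamma/2$;
- *heavy* if its cluster is heavy, where from now on $K=S([-N,N]^2)$.

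Each property is determined within distance $O(n)$ of $x$, and empty vertices are sparse.

Let $\Lambda$ be a square or the whole torus, of side $R\le e^{\Gamma n}$. Let $\Lambda^\circ$ be the set of its vertices farther than $n^2$ from its complement. Let $J_h$ and $J_m$ count the heavy and marked vertices of $\Lambda^\circ$. Let $\mathcal S$ be the event that at least half of $\Lambda^\circ$ is sparse.

**Lemma 6.** *Let $N$ be large enough, and let $\nu$ have total mass at most $1$.*

*(a) $\nu(x\text{ mixed})\le e^{-3\Gamma n}+e^{C\varepsilon n}\mathcal D_{Q_x}$.*

*(b) $\nu(x\text{ empty})\le e^{-\Gamma n}+e^{(\Gamma+C\varepsilon)n}\mathcal D_{Q_x}$.*

*(c) For $j\ge1$, $\ \nu(\mathcal S,\ J_h\ge j,\ J_m\le n^3j)\le e^{-cn}+e^{C\varepsilon n}\mathcal D_\Lambda/\sqrt j$.*

*(d) Suppose $\nu$ is a translation-invariant probability measure with $\mathcal D_0\le e^{-C_1\varepsilon n}$, for a large enough $C_1(q)$. Then its energy satisfies $e_d-e(\nu)=\ell\,\nu(\chi_0)/P_\infty+o(1)$. Moreover, with $C'$ independent of $n$,*
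$$\nu(0\text{ not empty})\le C'(e_d-e(\nu))+o(1).$$

*Proof.* (a) If $\min(N_0,N_1)>0$, there is a front within distance $\rho n+1$ of $B(x,Nn)$. The changes in Lemma 5 alter $N_0$ and $N_1$ by at most $C\rho^2$. So the lemma can be iterated about $N/C\rho^2$ times, gaining a factor $e^{-cn/2}$ each time. Its constant $c$ does not depend on $N$, so a large $N$ gives the claim.

(b) We build a droplet of colour $1$ at $x$. A first move creates an open circuit of colour $1$ around $x+n\varepsilon W$ with probability at least $e^{-C\varepsilon n}$, by Lemma 1(a). We then increase the radius, in steps of at most $\varepsilon$, to $r=1-\varepsilon/N$. Finally we slide the droplet a distance $Nn$ along an axis.

These moves are as in Step 3. The innermost circuit of colour $1$ around the current stadium replaces the lowest crossing, and the outer set is the $\varepsilon n$-neighbourhood of the next stadium. Revealed other-coloured clusters are original ones, hence not large, and miss the comparison domain.

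By Lemma 4(a) and (2), the exponents for growth telescope to at most $\Gamma$, and sliding adds at most $C(1-r)N=C\varepsilon$. At the end $N\le N_1(x)\le C\rho N$, so $x$ is mixed. Apply (7) and (a).

(c) Either at least $j/2$ vertices of $\Lambda^\circ$ are not sparse, or at least $j/2$ are both heavy and sparse.

In the first case, on $\mathcal S$, the isoperimetric inequality in $\Lambda^\circ$ gives $c\sqrt j$ non-sparse vertices with a sparse neighbour. These are mixed, so (a) and Markov's inequality apply.

In the second case, let $x$ be heavy and sparse. Its cluster lies in $B(x,Nn)$, since otherwise $N_1(x)\ge N$. Its mass therefore exceeds $\Gamma$, and there is a front nearby. A thin change in Lemma 5 lowers $M(Q_x)$ by at most $C\varepsilon$. So both kinds of change leave $x$ marked, and they alter $J_m$ by $O(n^2)$. Hence
$$\sum_x\nu(x\text{ heavy and sparse},\ J_m\le n^3j)\le e^{-cn}\sum_x\nu(x\text{ marked},\ J_m\le2n^3j)+e^{C\varepsilon n}\mathcal D_\Lambda .$$
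The sum on the right is at most $2n^3j$. Divide by $j/2$.

(d) By (6), resampling $B(0,2m)$ changes $\nu$ by $o(1)$ in total variation. Lemma 2 gives $\nu(Z_0)=o(1)$, and likewise $\nu(\omega_0)=-p_c\,e(\nu)+o(1)$. This is the first claim.

For the second, let $\mathcal A_z$ be the event that $z$ is connected to $\partial B(z,sn/2)$ while $M(B(z,2sn))\le\alpha$. Resample $B(z,3sn)$. On $\mathcal A_z$ there is a radius $k\in[sn,2sn]$ such that at most $C\alpha n/s$ vertices of $\partial B(z,k)$ are joined to $\partial B(z,3sn)$ by open edges outside $B(z,k)$.

For fixed $k$, explore these connections. What remains is a free measure with that many spins prescribed. Removing the prescription costs $e^{C\alpha n/s}$, and replacing $\beta$ by $\beta_c$ costs $e^{Cs^2n}$. The connection from $z$ then has probability at most $e^{-sn/C}$. For $\alpha\ll s^2$, (8) gives $\nu(\mathcal A_z)\le e^{-cn}$. Therefore
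$$\nu(0\text{ not empty})\le o(1)+\nu\big(M(B(0,3Nn))>\alpha\big),$$
and Markov's inequality concludes. ∎

### The plateau

*Proof of (i).* Let $X$ be the process. Let $X^{\mathcal M}$ use the same initial state and randomness, but suppress updates that leave $\mathcal M$. It is stationary with law $\mu$.

A suppressed update would merge at most four clusters into a supercritical one. Size is subadditive for intersecting sets, so their total size is at least $2\Gamma-o(1)$. By Lemma 3(a), suppressions occur at rate at most $e^{-\Gamma n+o(n)}$ per site.

This rate equals $\mathcal D_0$ for $\nu=\mu$. Lemma 3 also gives $\mu(\chi_0)\to0$. So $e(\mu)\to e_d$ by Lemma 6(d).

A discrepancy between $X$ and $X^{\mathcal M}$ starts at a suppression and spreads through chains of clock rings at neighbouring sites. It reaches the neighbourhood of the origin by time $t$ with probability at most
$$t\,\min(L,\,Ct+n)^2\,e^{-\Gamma n+o(n)}+o(1).$$
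For $t\le e^{\lambda/\delta}$ with $\lambda<\lambda(a)$, this tends to zero. Hence $\phi_E(t)\to e_d-e_o=\ell$ uniformly. ∎

This coupling follows [4], as does the use of thin annular blocks above.

### The end of the plateau

The relative entropy of any initial law with respect to $\pi$ is at most $CL^2$. If $f_t$ is the density at time $t$, the entropy decreases at rate at least $4\mathcal D(\sqrt{f_t})$. So for a translation-invariant start,
$$\int_0^\infty\mathcal D_0\big(\sqrt{f_t}\big)\,dt\le C.\tag{9}$$
Since $\mathcal D_0(\sqrt f)$ is convex in $f$, the law averaged over any time interval of length $t$ has $\mathcal D_0\le C/t$.

*Proof of (iv).* Average over $[0,e^{(\Gamma+\zeta)n}]$ and take $\varepsilon\ll\zeta$. By Lemma 6(b), the origin is empty with probability $o(1)$. By Lemma 6(d), the averaged energy is at most $e_d-1/C'+o(1)$. ∎

*Proof of (ii).* Fix a small $\zeta<\Gamma/100$, and take $\varepsilon\ll\zeta$. If $a\le\lambda_0/3$, let $\Lambda$ be the torus, so that $R=L$. Otherwise let $\Lambda$ be a square of side $R=e^{(\Gamma/3+2\zeta)n}\ll L$. Put
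$$t_1=e^{(\Gamma+2\zeta)n}/R^2,\qquad t_2=e^{(\Gamma/3+7\zeta)n},\qquad\Delta_0=t_1^2\,e^{-\zeta n}.$$
For small $\zeta$ we have $t_1+t_2\le e^{\lambda/\delta}$. Let $\hat\nu_t$ be the law of $X$ averaged over $[t,t+t_1]$.

Suppose, for a contradiction, that along a sequence $\delta\to0$ we have $\phi_E>\ell-\eta$ up to time $t_1+t_2$. For small $\eta$, Lemma 6(d) gives
$$\hat\nu_t(\mathcal S^c)\le0.01\qquad(t\le t_2).\tag{10}$$

*Step 1: localisation.* Let $\tilde\pi$ be $\pi$ conditioned on the open edges outside $\Lambda$ forming no supercritical component. Let $\tilde X$ be the dynamics with only this constraint, started from $\mu$. When $\Lambda$ is the torus, these are just $\pi$ and $X$.

Otherwise, all update rules have range $O(n)$, so discrepancies from $X^{\mathcal M}$ spread at speed at most $n^4$. The expected number of suppressions of $X^{\mathcal M}$ within distance $2n^4t_1$ of $\partial\Lambda$, up to time $t_1$, is at most $Rt_1^2e^{-\Gamma n+o(n)}=o(1)$.

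So with high probability the three processes agree within distance $2n^2$ of $\partial\Lambda$ until time $t_1$. Then $X=\tilde X$ on $\Lambda$, and $\tilde X$ has no heavy vertex outside $\Lambda^\circ$. Lemma 6(a)–(c) holds in $\Lambda^\circ$ with $\tilde\pi$ in place of $\pi$, because the moves stay inside $\Lambda$.

*Step 2: static bounds.* Put $G=1/\tilde\pi(\mathcal M)$, and let $J$ be the total number of heavy vertices. For $j\ge1$,
$$\tilde\pi(J=0)\le\frac2G,\qquad\tilde\pi(J\le3j)\le\frac{e^{Cnj}}G,\qquad\tilde\pi(J\le3j,\ J_m>n^3j)\le\frac{e^{-nj}}G.\tag{11}$$
Given $J=0$, Lemma 3 bounds the probability of a supercritical cluster by $R^2e^{-\Gamma n+o(n)}=o(1)$. This is the first bound. The second follows by closing the edges of the heavy clusters, at a cost $(CR^2)^{3j}$ in weight and multiplicity.

In the third event, at least $cnj$ marked vertices survive this closing and are far enough apart for Lemma 3 to apply to them successively. Summed over its position, each costs $R^2e^{-3\Gamma n/4+o(n)}\le e^{-cn}$. The resulting factor $e^{-cn^2j}$ beats $e^{Cnj}$.

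*Step 3: nucleation and first growth.* Let $\bar\nu=g\tilde\pi$ be the law of $\tilde X$ averaged over $[0,t_1]$. The initial density is at most $G$, so $g\le G$. We truncate at a level, as in the spectral-profile method [19]. For $\Delta>0$ put
$$u_\Delta=\big(\sqrt g-\sqrt{Ge^{-\Delta}}\big)_+ .$$
Let $\tilde f_t$ be the density of $\tilde X_t$. Cauchy–Schwarz and the forward equation give
$$\mathcal D(u_\Delta)\le\frac14\mathcal D\Big(g,\ln_+\frac g{Ge^{-\Delta}}\Big)=\frac1{4t_1}\tilde\pi\Big[(\tilde f_0-\tilde f_{t_1})\ln_+\frac g{Ge^{-\Delta}}\Big]\le\frac\Delta{t_1}.$$
Moreover $g\le4u_\Delta^2$ wherever $g\ge4Ge^{-\Delta}$.

First, $\bar\nu(J=0)\to0$. By (11) and Lemma 3, we may discard the part of $\{J=0\}$ where $g<4Ge^{-n}$, and the part where less than half of $\Lambda^\circ$ is empty. For the rest, apply Lemma 6(b) to $u_n$ and sum over $x$. The bound is $o(1)+e^{(\Gamma+C\varepsilon)n}/(R^2t_1)=o(1)$.

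Next consider $J=J_h\in[j,2j)$, for $j=1,2,4,\dots$. By (11), we may discard the parts where $J_m>n^3j$ or $g<4Ge^{-n^2j}$. Take $\Delta=\min(\Delta_0,n^2j)\le n\sqrt{j\Delta_0}$. By Lemma 6(c) for $u_\Delta$, the remaining part of $\mathcal S\cap\{g\ge4Ge^{-\Delta_0}\}$ has $\bar\nu$-measure at most
$$4e^{-cn}+\frac{4e^{C\varepsilon n}\Delta}{t_1\sqrt j}\le4e^{-cn}+4n\,e^{(C\varepsilon-\zeta/2)n}.$$
There are $O(n)$ values of $j$. With (10), we obtain
$$\bar\nu\big(g\ge4Ge^{-\Delta_0}\big)\le0.01+o(1).\tag{12}$$

If $a\le\lambda_0/3$, then $\Delta_0\gg L^2$ and $G\le e^{CL^2}$. The complementary event then has measure at most $4Ge^{-\Delta_0}=o(1)$, a contradiction. From now on, $a>\lambda_0/3$.

*Step 4: the free energy lost in $\Lambda$ is not restored from outside.* We use a local entropy balance in the style of Holley and Stroock [20]. Let $g_t$ be the density of the marginal of $\hat\nu_t$ on $\Lambda$ with respect to the marginal $\tilde\pi_\Lambda$.

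Let $\psi$ be $0$ below $\ln G-2\Delta_0/3$, be $1$ above $\ln G-\Delta_0/3$, and be linear in between. Put
$$\Phi(v)=\int_0^v\psi(\ln w)\,dw,\qquad I(t)=\tilde\pi_\Lambda[\Phi(g_t)].$$
The function $\Phi$ is convex and $1$-Lipschitz. By (12) and Step 1, $I(0)\le0.01+o(1)$.

Updates at interior sites of $\Lambda$ are reversible for $\tilde\pi_\Lambda$, so they do not increase $I$. A boundary site contributes to $I'$ a sum, over pairs of configurations in $\Lambda$, of the net probability current times the change of $\psi(\ln g_t)$.

Both transition rates in such a pair are bounded above and below, and so is the ratio of the two $\tilde\pi_\Lambda$-weights. Hence $\ln g_t$ increases by at most $C$ in the direction of the current, and $\psi(\ln g_t)$ by at most $C/\Delta_0$. By Cauchy–Schwarz, the absolute currents at one site sum to at most $C\sqrt{\mathcal D_0}$, evaluated for $\hat\nu_t$. By (9), for $t\le t_2$,
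$$I(t)-I(0)\le CR\sqrt{t_2}/\Delta_0=Ce^{(-\Gamma/6+21\zeta/2)n}=o(1).$$

Since $\Phi(v)\ge v/2$ for $v\ge2Ge^{-\Delta_0/3}$, every event $\mathcal A$ determined in $\Lambda$ satisfies
$$\hat\nu_t(\mathcal A)\le0.02+o(1)+2Ge^{-\Delta_0/3}\,\tilde\pi(\mathcal A)\qquad(t\le t_2).\tag{13}$$

*Step 5: conclusion.* By (9), choose $t\le t_2$ such that $\hat\nu_t$ has $\mathcal D_\Lambda\le CR^2/t_2$. Put $j_0=\Delta_0/n^2$. Under $\tilde\pi$ we have $J\le J_h+CRn^2\le J_h+j_0$.

Let $\mathcal A$ be the union of $\{J_h<j_0\}$ and the events $\{j\le J_h<2j,\ J_m>n^3j\}$ for $j=j_0,2j_0,4j_0,\dots$. By (11) and (13), $\hat\nu_t(\mathcal A)\le0.02+o(1)$. By Lemma 6(c),
$$\hat\nu_t(\mathcal S\setminus\mathcal A)\le O(n)e^{-cn}+\frac{e^{C\varepsilon n}R^2}{t_2\sqrt{j_0}}=O(n)e^{-cn}+n\,e^{(C\varepsilon-\zeta/2)n}=o(1).$$
Together with (10), this bounds the total probability by $0.03+o(1)$, a contradiction. ∎

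*Proof of (iii).* The estimate $\bar\nu(J=0)\to0$ did not use (10). So with high probability a supercritical cluster appears in $\Lambda$ by time $t_1=e^{(\Gamma/3-2\zeta)n}$.

Take any fixed number of translates of $\Lambda$ at mutual distance at least $R\gg t_1$. With high probability, the evolution in each is determined by the initial data and the randomness within distance $R/3$ of it. Given the initial edges, the colours of the initial clusters are independent and uniform. We may therefore permute the colours independently in these neighbourhoods. The colours of the first supercritical clusters in the translates are thus asymptotically independent and uniform. Let the number of translates grow. ∎

## 3. Conclusions

For every $q>4$, the supercooled Potts phase survives in arbitrarily large volumes, on an energy plateau given by the latent heat. Its lifetime is $e^{\lambda_0/\delta}/L^2$ in small systems and $e^{\lambda_0/3\delta}$ in large ones, to leading exponential order. The crossover occurs at $L\approx e^{\lambda_0/3\delta}$, and beyond it all $q$ phases nucleate. Competition between colours does not change these exponents, because a front can always retract or release a droplet across a negligible barrier.

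The result has two limitations. First, the sharp exponent is proved from the restricted ensemble. For the infinite-temperature quench simulated in [1] we prove only the upper bound (iv); that this quench relaxes to the restricted ensemble is suggested by the data of [2] but remains unproved. Second, we show that the energy leaves the plateau by an amount independent of $\delta$, but we do not follow it down to the coarsening regime. That would require understanding the dense foam formed when the droplets meet.
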